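# Measure equivalence rigidity for automorphism groups of universal Coxeter groups and other free products

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $W_n$ be the universal Coxeter group of rank $n$. We prove that every countable group measure equivalent to $\mathrm{Out}(W_n)$ with $n\ge5$, or to $\mathrm{Aut}(W_n)$ with $n\geq 4$, is virtually isomorphic to it. The same holds with $W_n$ replaced by any free product of $n$ nontrivial finite groups. It also holds for the McCool groups and the loop braid groups of rank at least $4$.

## 1. Introduction

Let $W_n$ be the free product of $n$ copies of $\mathbb Z/2\mathbb Z$. A *coupling* of two countable groups is a nonzero standard $\sigma$-finite measure space on which they have commuting, free, measure-preserving actions, each with a fundamental domain of finite measure. Two groups are *measure equivalent* if they admit a coupling. A group is *ME-superrigid* if every countable group measure equivalent to it is isomorphic to it up to finite index and finite kernels. We prove the following result.

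**Theorem 1.1.** *The group $\mathrm{Out}(W_n)$ is ME-superrigid for $n\ge5$. The group $\mathrm{Aut}(W_n)$ is ME-superrigid for $n\ge4$.*

The proof applies to a larger class. Call a free product $G=G_1*\dots*G_n$ *admissible of rank $n$* if each $G_i$ is nontrivial and is finite or infinite cyclic. The decomposition is part of the data. An isomorphism of admissible free products is required to send factors to conjugates of factors.

Let $\mathrm{Aut}^s(G)$ be the group of automorphisms in this sense. Let $\mathrm{Aut}^0(G)$ be the finite index subgroup of those which agree on each $G_i$ with a conjugation. Their images in $\mathrm{Out}(G)$ are $\mathrm{Out}^s(G)$ and $\mathrm{Out}^0(G)$. If all factors are finite, then $\mathrm{Aut}^s(G)=\mathrm{Aut}(G)$. If all are infinite cyclic, then $\mathrm{Aut}^0(G)$ is the McCool group, which has finite index in the loop braid group [Da].

**Theorem 1.2.** *Let $G$ be admissible of rank $n$. Let $(\Lambda,\widehat\Lambda)$ be either $(\mathrm{Out}^0(G),\mathrm{Out}^s(G))$ with $n\ge5$, or $(\mathrm{Aut}^0(G),\mathrm{Aut}^s(G))$ with $n\ge4$.*

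1. *Every countable group measure equivalent to $\Lambda$ has a homomorphism to $\widehat\Lambda$ with finite kernel and finite index image.*
2. *If a free ergodic probability measure preserving action of a countable group is stably orbit equivalent to such an action of $\Lambda$, then the two actions are virtually conjugate.*

Both theorems come from a description of couplings.

**Theorem 1.3.** *Let $G,G'$ be admissible of ranks at least $5$. Every coupling of $\mathrm{Out}^0(G)$ and $\mathrm{Out}^0(G')$ has a measurable map, equivariant under both groups, to the set of isomorphisms $G\to G'$ modulo conjugation.*

*If the ranks are at least $4$, every coupling of $\mathrm{Aut}^0(G)$ and $\mathrm{Aut}^0(G')$ has such a map to the set of isomorphisms $G\to G'$.*

In particular, the measure equivalence class of $\mathrm{Out}^0(G)$ determines the factors of $G$.

In low rank, $\mathrm{Out}(W_3)\cong\mathrm{PGL}_2(\mathbb Z)$ is measure equivalent to surface groups, so it is not ME-superrigid. The group $\mathrm{Aut}(W_3)\cong\mathrm{Aut}(F_2)$ is commensurable with the mapping class group of the five-punctured sphere, so it is ME-superrigid by [Ki]. We leave open the case of $\mathrm{Out}(W_4)$, which has an exceptional outer automorphism [G1].

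Guerch proved in [G1] that all automorphisms of $\mathrm{Out}(W_n)$ for $n\ge5$, and of $\mathrm{Aut}(W_n)$ for $n\ge4$, are inner. He then showed that $\mathrm{Out}(W_n)$ is its own abstract commensurator for $n\ge5$ [G2]. An isomorphism between finite index subgroups defines a countable coupling, so these results correspond to the atomic case of Theorem 1.3.

Measure equivalence rigidity was established by Furman for higher rank lattices [Fu1], by Kida for mapping class groups [Ki], and by Guirardel and Horbez for $\mathrm{Out}(F_N)$ [GH3]. The last of these is the closest to our results. Its proof rests on a theory of canonical splittings for subgroups of $\mathrm{Out}(F_N)$, which we do not use.

Following the strategy of Ivanov, as adapted to couplings by Kida, we show that almost every point of a coupling defines an isomorphism between two graphs. The vertices of our graphs are the *leaves*, that is, the free splittings which cut off a single factor. For $W_n$, this graph was introduced and shown to be rigid in [G2]. The geometric input comes from the outer space of a free product [GL1] and the work on its boundary in [GH2], [BGH] and [GHL].

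In outline, the proof runs as follows. A *star* is a family of $n-3$ compatible leaves. Its stabilizer has $n-3$ commuting normal subgroups which are virtually free and nonamenable. Counting such subgroups is the method used for commensurators in [HW] and [G2].

Given a cocycle defined on this stabilizer, we simplify the target by successive quotients, and we show that each quotient makes at most one of these subgroups non-proper. The main new tool is Lemma 3.2. It produces elements of a free group fixed by a cocycle, and it handles quotients such as $\mathrm{Aut}\to\mathrm{Out}$. The count is tight, which forces the cocycle to preserve a star (Section 3). In Section 4 we match the leaves of corresponding stars. The rigidity of the graph of leaves is proved in the appendix.

## 2. Preliminaries

### 2.1. Leaves and stars

Let $G$ be admissible of rank $n$. A *free splitting* is a minimal nontrivial action on a simplicial tree with trivial edge stabilizers, in which each $G_i$ is elliptic. The *free factors* are $G$ and the nontrivial vertex groups of free splittings. They are admissible, so they have a rank. A *free factor system* is the set of conjugacy classes of free factors $A_1,\dots,A_m$ with $G=A_1*\dots*A_m$ and $m\ge2$. If $m=2$, it determines a one-edge splitting. A *turn* is an ordered pair of distinct edges at a vertex.

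We use the following standard facts. The group $G$ is virtually free. Centralizers of nontrivial elements are amenable, so nonamenable subgroups have trivial centralizer. Free factors are malnormal, and a nontrivial intersection of free factors is a free factor of each. Nested free factors of equal rank coincide.

If an element of $\mathrm{Out}^0(G)$ preserves a free splitting, then each edge of the tree is fixed by exactly one of its representatives. Stabilizers of splittings are described in [Le]. In particular, the stabilizer of $A_1*A_2$ is
$$\mathrm{Aut}^0(A_1)\times\mathrm{Aut}^0(A_2).\tag{2.1}$$
Thus $\mathrm{Out}^0(G)$ is finite in rank at most $2$, and $\mathrm{Aut}^0(G)$ is virtually free in rank $2$. In rank $3$ the spine of outer space [GL1] is a tree, with finite edge stabilizers and virtually cyclic vertex stabilizers. So $\mathrm{Out}^0(G)$ is then virtually free. Throughout, "virtually free" includes "finitely generated".

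A *leaf* is a one-edge splitting $L$ of the form $G=A_L*P$ with $P$ of rank one. It is determined by the conjugacy class of $A_L$. Its *type* is the index $i$ such that $P$ is conjugate to $G_i$. The *twist of $L$ by $w\in A_L$* is the identity on $A_L$ and conjugates $P$ by $w$. By (2.1), the twists form a finite index subgroup, isomorphic to $A_L$ when $n\geq 3$, of the kernel of $\mathrm{Stab}(L)\to\mathrm{Out}^0(A_L)$.

Two splittings are *compatible* if they have a common refinement. Pairwise compatible leaves have a common refinement [GL2, Appendix A]. Hence the maximal families of compatible leaves correspond to *bases*: decompositions $G=P_1*\dots*P_n$ with $P_i$ conjugate to $G_i$, up to simultaneous conjugation.

Two bases are *$i$-adjacent* if they have the same leaves of all types other than $i$. The group $\mathrm{Aut}^0$ of a free product is generated by partial conjugations and inner automorphisms of the factors (see [Gi]). Consequently, two bases containing a given family of leaves are joined by a sequence of adjacencies whose types do not occur in that family.

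For $n\ge4$, a *star* is a family $S$ of $n-3$ compatible leaves. We identify it with their common refinement, whose central vertex group $B$ has rank $3$. For $W_n$ these are the $W_3$-stars of [G2]. Let $H_S$ be the stabilizer of $S$ in $\mathrm{Out}^0(G)$. For $L\in S$, restricting to $B$ the representative which fixes the edge of $L$ gives a surjection
$$\rho_L:H_S\to\mathrm{Aut}^0(B).$$
Up to a finite direct factor, these *coordinates* identify $H_S$ with the group of tuples in $\mathrm{Aut}^0(B)^{n-3}$ whose entries have the same outer class. The twists of $L$ by elements of $B$ form a normal subgroup $\Gamma_{L,S}\cong B$, on which $H_S$ acts through $\rho_L$. These $n-3$ subgroups commute.

**Lemma 2.1.** *Let $n\ge5$, and let $L\ne L_1$ be leaves.*

1. *Suppose that the twist $D$ of $L$ by an element $w$ of infinite order preserves $L_1$. Then $L$ and $L_1$ are compatible, a power of $w$ is conjugate into $A_{L_1}$, and $D$ has infinite order in $\mathrm{Out}^0(A_{L_1})$.*
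2. *Only finitely many elements of $\mathrm{Out}^0(G)$ act as a conjugation on each of $A_L$ and $A_{L_1}$.*
3. *The only star with finite $H_S$-orbit is $S$.*

**Proof.** (1) Write $A=A_L$ and $A_1=A_{L_1}$, and let $T$ be the tree of $A*P$. The group $A_1$ is not elliptic in $T$. Let $T_1$ be its minimal subtree. Replace $D$ by a power acting trivially on the finite graph $A_1\backslash T_1$.

Let $e$ be an edge of $T_1$, with endpoint $v$ in the orbit of the vertex fixed by $A$. The representative of $D$ fixing $e$ preserves $A_1$. It acts on $G_v$ as conjugation by some conjugate $w_e$ of $w^{-1}$. If $A_1\cap G_v\ne1$, then $w_e\in A_1\cap G_v$ by malnormality. Elements of $A_1$ which are conjugate in $G$ are conjugate in $A_1$, so there is only one $A_1$-orbit of such vertices with $A_1\cap G_v\neq1$. There is also at most one $A_1$-orbit of conjugates of $P$ inside $A_1$.

Hence $A_1\backslash T_1$ is a segment whose interior vertex groups are trivial. After conjugating, $A_1=E*gPg^{-1}$, where $E=A_1\cap A$ has rank $n-2$ and contains $w$, and the lifted segment starts with the edge $e$ joining $A$ to $P$.

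The representative fixing $e$ fixes this whole segment. Its fixed subtree is $\langle Z_A(w),P\rangle e$, and $Z_A(w)\subseteq E$. So $A_1\subseteq E*P$, and equality follows by comparing ranks. All three conclusions follow.

(2) These elements form a subgroup of a virtually free group. By (1), it has no element of infinite order.

(3) Let $L_1\notin S$ be a leaf with finite $H_S$-orbit. By (1) it is compatible with every leaf of $S$, so it splits $B$ nontrivially. Twisting a leaf of $S$ by an element of $B$ which is hyperbolic in $L_1$ now contradicts (1). ∎

### 2.2. Relative outer spaces

We write $\mathrm{Fin}(Z)$ for the set of nonempty finite subsets of $Z$.

Let $\mathcal F=\{[A_1],\dots,[A_m]\}$ be a free factor system of $G$ with $m\ge3$. A subgroup is *peripheral* if it is conjugate into some $A_i$. We use the following objects.

- $K$ is the compactified projective outer space of $(G,\mathcal F)$, and $K_\infty\subset K$ is the Borel set of arational trees.
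- $\mathbb S$ is the countable set of free splittings whose nontrivial vertex groups are the conjugates of the $A_i$.
- $\mathbb D$ is the countable set of conjugacy classes of proper nonperipheral free factors relative to $\mathcal F$.
- $\mathrm{FF}$ is the hyperbolic graph whose vertices are the free splittings relative to $\mathcal F$. Two are adjacent if they are compatible or share a nonperipheral elliptic element.

**Theorem 2.2.** *The following hold, with equivariance under the stabilizer of $\mathcal F$.*

1. [Ho, GHL] *There are equivariant Borel maps to $\mathrm{Fin}(\mathbb D)$ from $K\setminus K_\infty$, and from the set of triples of distinct points of $\partial\mathrm{FF}$.*
2. [GH2] *There is a continuous equivariant map $\pi:K_\infty\to\partial\mathrm{FF}$. If points of outer space converge to $T\in K_\infty$, their images in $\mathrm{FF}$ converge to $\pi(T)$.*
3. [Ho] *Arational trees have dense orbits and trivial arc stabilizers. Their point stabilizers are peripheral or cyclic.*
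4. [BGH, GHL] *There are Borel maps $\mu_l:\partial\mathrm{FF}\to\mathrm{Prob}(\mathbb S)$ with $\|\mu_l(\lambda\xi)-\lambda\mu_l(\xi)\|_1\to0$ for all $\lambda$ and $\xi$.*

*The same statements hold for a free group with a nonsporadic, possibly empty, free factor system.*

The barycenter map of [GHL] takes values in finite sets of free splittings. To obtain (1), take the nonperipheral vertex groups of their one-edge collapses. In [BGH], the maps of (4) are defined on $K_\infty$. They pass to $\partial\mathrm{FF}$ by averaging over the vertices of the fibres of $\pi$, which are finite-dimensional simplices; see [GH1, Proposition 13.5] and [GHL, Part II].

Let $\mathbb E$ be the set of pairs in $\mathbb S^2$ at distance greater than $4$ in $\mathrm{FF}$.

**Lemma 2.3.** *The kernel of $\mathrm{Stab}(\mathcal F)\to\prod_i\mathrm{Out}^0(A_i)$ acts on $\mathbb E$ with amenable stabilizers.*

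**Proof.** Suppose that a nonamenable subgroup $U$ of the kernel preserves $S,S'\in\mathbb S$. Let $e$ be an edge of $S$ at the vertex $v$ fixed by a nonamenable $A_i$. The representative of $u\in U$ fixing $e$ acts on $A_i$ as conjugation by an element $\tau_e(u)$. The group $U$ lies in the twist group $\prod_i A_i^{\deg_i}/Z(A_i)$ of $S$ [Le], so we can choose $i$ and $e$ with $\tau_e(U)$ nonamenable.

Call two edges at $v$ *tied* if their homomorphisms $\tau$ agree on a finite index subgroup of $U$. Since $\tau_{ae}=a\tau_ea^{-1}$, the class of $e$ meets each $A_i$-orbit at most once. Fold initial segments of the edges of this class together, equivariantly, into one edge $f$. The resulting refinement $\widehat S$ of $S$ is invariant under a finite index subgroup, which we rename $U$. In $\widehat S$, the edge $f$ is tied to no other edge at $v$. Let $S_1$ be the one-edge splitting dual to $f$.

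In $S'$, choose a segment which embeds in the quotient, has nontrivial endpoint stabilizers $R,R'$, and has trivial interior stabilizers. The group $R*R'$ is elliptic in a nontrivial collapse of $S'$.

Every $u\in U$ has a representative fixing this segment. This representative normalizes $R$ and $R'$, so it also fixes the segment $J$ between their fixed points in $\widehat S$. Thus $J$ can contain a translate of $f$ only at an endpoint in the orbit of $v$. In particular it contains at most one.

If it contains none, then $R*R'$ is elliptic in $S_1$. Otherwise $R$ and $R'$ are free factors of adjacent vertex groups of $S_1$, so $R*R'$ is elliptic in a splitting compatible with $S_1$. In both cases $d(S,S')\le4$. ∎

We also need two index theorems.

**Theorem 2.4.** *Let $F$ be free of rank $r\ge2$. Let $T$ be a minimal nontrivial $F$-tree with trivial arc stabilizers, which is simplicial or has dense orbits. Let $\overline T$ be its completion.*

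1. [GaL] *There are finitely many orbits of directions at branch points, and point stabilizers have rank less than $r$.*
2. [LL, CH] *There is a map $\mathcal Q:\partial F\to\overline T\cup\partial T$, natural under automorphisms and homotheties, which is injective over $\partial T$. Its fibre over $o\in\overline T$ is the union of $\partial F_o$ and finitely many $F_o$-orbits.*

For simplicial trees this is elementary. In general $\mathcal Q(\xi)$ is the limit of an orbit along the prefixes of $\xi$, in the observers' topology. Hence distances between translates of centres of triples of points $\mathcal Q(\xi)$ are Borel functions of the data.

### 2.3. Cocycles

Let a countable group $\Gamma$ act on a standard probability space $X$, preserving the measure. Let $c:\Gamma\times X\to\Lambda$ be a cocycle to a countable group. We ignore null sets.

For a Borel $\Lambda$-space $Z$, we say that $\Gamma$ *has a measure on $Z$* if there is a measurable map $\nu:X\to\mathrm{Prob}(Z)$ with
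$$\nu(\gamma x)=c(\gamma,x)\nu(x).$$
A *partial measure* is such a map defined on an invariant set of positive measure. *Approximate measures* are maps $\nu_l:X\to\mathrm{Prob}(Z)$ with $\int\|\nu_l(\gamma x)-c(\gamma,x)\nu_l(x)\|\,dx\to0$ for each $\gamma$, in total variation. If $Z$ is countable, the largest atoms of a measure give an equivariant map $X\to\mathrm{Fin}(Z)$.

The following facts are standard.

**(P1)** There is a largest invariant set on which $\Gamma$ has a measure on $Z$. If the action and the cocycle extend to a group $H$ normalizing $\Gamma$, this set is $H$-invariant.

**(P2)** A partial measure on $Z$ defines a measure-preserving extension, contained in $X\times Z$, of an invariant subset of $X$. If $Z$ is countable, then over one orbit in $Z$ the lifted cocycle is cohomologous to one with values in a point stabilizer. Partial measures over an extension integrate to partial measures over $X$.

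**(P3)** Let $\Pi$ be a Poisson boundary of $\Gamma$ for a symmetric measure of full support. The action on $\Pi\times X$ and its extensions is amenable. So over these spaces there are equivariant maps to $\mathrm{Prob}(Z)$ for every cocycle and every compact metrizable $Z$. If $Z$ is countable, every bounded equivariant map $\Pi\times X\to\ell^2(Z)$ is independent of the first variable [Ka].

**(P4)** Suppose that equivariant maps from a nonsingular $\Gamma$-space to $\mathrm{Prob}(Z)$ exist, and that all of them have finite support almost everywhere. Then there is a largest such support. To see this, maximize $\int\arctan|\mathrm{supp}|$ for an equivalent probability measure, using countable convex combinations. This argument is due to Adams [Ad].

We call $\Gamma$ *proper at $x$* if $\gamma\mapsto c(\gamma,x)$ is finite-to-one, and *proper in $\Lambda$* if this holds almost everywhere. Let $\Gamma$ act on $X\times\Lambda$ by $\gamma(x,\lambda)=(\gamma x,c(\gamma,x)\lambda)$.

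**(P5)** The largest invariant subset of $X\times\Lambda$ with an equivariant map to $\mathrm{Prob}(\Gamma)$ is $\{x:\Gamma\text{ is proper at }x\}\times\Lambda$.

For one inclusion, enumerate $\Lambda$, and take the inverses of the finitely many $\gamma$ for which $c(\gamma,x)\lambda$ comes first. For the other, an equivariant map gives a function $f\geq 0$ with $\sum_\gamma f(\gamma\omega)=1$. For $E$ of finite measure, $\int f(\omega)\sum_\gamma1_E(\gamma\omega)\,d\omega$ is then finite, so almost every orbit visits $E$ finitely often.

By (P5), the set where $\Gamma$ is proper is unchanged under cohomology and is invariant under any group normalizing $\Gamma$.

We call $\Gamma$ *bounded in $\Lambda$* if it has a measure on a countable $\Lambda$-set with finite stabilizers. The random variables $c(\gamma,\cdot)$ then form a tight family. If $\Gamma$ is proper, no family indexed by infinitely many elements of $\Gamma$ is tight.

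Finally, suppose that $\Lambda$ acts by automorphisms on a countable group $N$. Equivariant maps $X\to\mathrm{Fin}(N)$ are stable under unions, products and inverses. Their essential union is attained by an increasing sequence, and it is a subgroup
$$\mathrm{Fix}_\Gamma(x)\le N.$$
The map $x\mapsto\mathrm{Fix}_\Gamma(x)$ is equivariant under any group normalizing $\Gamma$.

## 3. Stabilizers of stars

### 3.1. Properness in quotients

Recall that a Borel action of $N$ on $Z$ is *Borel amenable* if there are Borel maps $r_l:Z\to\mathrm{Prob}(N)$ with $\|r_l(az)-ar_l(z)\|_1\to0$ for all $a,z$. This holds for countable sets with amenable stabilizers. It also holds for $Z=\partial N$ when $N$ is virtually free.

**Lemma 3.1.** *Let $\Gamma$ be virtually free, nonamenable, and proper in $\Lambda$. Let $N\lhd\Lambda$, and let $Z$ be a $\Lambda$-space on which $N$ acts Borel amenably. If $\Gamma$ has approximate measures on $Z$, then $\Gamma$ is proper in $\Lambda/N$.*

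**Proof.** Choose coset representatives $\sigma(q)$ for $q\in\Lambda/N$. The maps $(q,z)\mapsto\sigma(q)r_l(\sigma(q)^{-1}z)$ show that $\Lambda$ acts Borel amenably on $\Lambda/N\times Z$.

Integrate these maps against the approximate measures, and then apply the map $X\times\Lambda\to\mathrm{Prob}(\Gamma)$ of (P5). This gives maps $X\times\Lambda/N\to\mathrm{Prob}(\Gamma)$ which are asymptotically equivariant, locally in measure. Pushing them forward by an orbit map and taking a weak-$*$ limit gives an equivariant map $X\times\Lambda/N\to\mathrm{Prob}(\partial\Gamma)$.

Let $Y$ be the set where $\Gamma$ is not proper in $\Lambda/N$. A triple in $\partial\Gamma$ has a barycenter in $\mathrm{Fin}(\Gamma)$. So by (P5), every equivariant map $Y\times\Lambda/N\to\mathrm{Prob}(\partial\Gamma)$ is supported on at most two points. The largest support given by (P4) is invariant under right translation by $\Lambda/N$, so it depends only on $x$. If $Y$ had positive measure, integrating over $Y$ would give a nonzero finite $\Gamma$-invariant measure on $\partial\Gamma$. There is none. ∎

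The claim in the next proof is a measured analogue of the description of the fixed points at infinity of a free group automorphism [GJLL].

**Lemma 3.2.** *Let $N$ be infinite and virtually free. Consider a cocycle to $\mathrm{Aut}(N)$, defined on a group with commuting subgroups $\Gamma$ and $C$. If $\Gamma$ has no partial measure on $\partial N$, then $\mathrm{Fix}_C(x)$ is nonamenable almost everywhere.*

**Proof.** Where $\mathrm{Fix}_C(x)$ is infinite and amenable, its two limit points give $\Gamma$ a measure on $\partial N$. So it suffices to rule out that $\mathrm{Fix}_C(x)$ is finite on a set $Y$ of positive measure. Let $F$ be a characteristic free subgroup of finite index in $N$, and let $\Pi$ be a Poisson boundary of $C$.

**Claim.** *Every $C$-equivariant map $\Pi\times Y\to\mathrm{Prob}(\partial F)$ has finite support almost everywhere.*

Assume the claim. By (P3) and (P4) there is a largest support $D(b,x)$. Since $\Gamma$ commutes with $C$, maximality gives $D(b,\gamma x)=c(\gamma,x)D(b,x)$ for $\gamma\in\Gamma$. Fixing a generic $b$ gives $\Gamma$ a partial measure on $\partial N$, a contradiction.

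Suppose now that the claim fails. Sample an independent sequence and delete repetitions. This gives a $C$-space $\Omega$, which is a relatively measure-preserving extension of an invariant subset of $\Pi\times Y$, with pairwise distinct equivariant maps $\xi_1,\xi_2,\ldots:\Omega\to\partial F$. We allow ourselves to pass to further such extensions, to invariant subsets, and to invariantly chosen subsequences.

It suffices to construct an equivariant map
$$\Omega\to\mathrm{Fin}(F\setminus\{1\}).\tag{3.1}$$
Indeed, by integration and (P3), it gives $C$ a partial measure on $F\setminus\{1\}$ over $Y$, contrary to the finiteness of $\mathrm{Fix}_C$.

Among all allowed choices, take one with an equivariant finitely generated subgroup $F'(\omega)\le F$ of least rank whose boundary contains all the $\xi_i(\omega)$. Choosing bases of $F'(\omega)$ measurably gives a cocycle over $\Omega$ to the automorphism group of a free group of this rank. So we may assume that $F'=F$.

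Next take a maximal equivariant proper free factor system of $F$, again over all allowed choices. If it is sporadic, it determines a one-edge free splitting. Otherwise (P3) gives an equivariant measure on its compactified outer space. By maximality and Theorem 2.2(1), this measure is carried by arational trees. In both cases, after an extension, we have an equivariant projective tree $T(\omega)$ to which Theorem 2.4 applies.

Suppose that $a\xi_i=\xi_j$ for some $a\ne1$, allowing $i=j$, and take the first such pair $(i,j)$. If $\xi_i$ has nontrivial stabilizer, the two generators of this stabilizer define (3.1). Otherwise $a$ is unique and defines (3.1).

So we may assume that the $\xi_i$ lie in distinct $F$-orbits. If infinitely many had the same image $o$ under $\mathcal Q$, then infinitely many would lie in $\partial F_o$. This contradicts minimality of the rank. Passing to a subsequence, the points $\mathcal Q(\xi_i)$ are therefore distinct. Consider the centres of their triples.

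*Suppose there are finitely many centres.* By Ramsey's theorem, at some centre $o$ infinitely many of the $\mathcal Q(\xi_i)$ lie in distinct directions. Take the first such centre, and the first two distinct directions among these which lie in the same orbit. The unique element of $F$ carrying one to the other defines (3.1).

*Suppose there are infinitely many centres.* Let $I_l$ be the convex hull of the centres given by the first $l$ points. For large $l$, the finite tree $I_l$ contains two distinct directions in the same orbit. In the simplicial case this is because its number of edges tends to infinity. In the other case it is because branch points are dense in every arc. Take the first $I=I_l$ which meets a nontrivial translate of itself in an arc, and then the first integer $q$ for which
$$D=\{a\ne1:\ aI\cap I\text{ contains an arc of length at least }\mathrm{diam}(I)/q\}$$
is nonempty.

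The set $D$ is finite. Otherwise there would be distinct elements $a_p$ mapping a fixed arc $J$ into an edge of $I$, with the restrictions $a_p|_J$ converging. For large $p\ne p'$, the elements $a_{p'}^{-1}a_p$ would translate the middle of $J$ by arbitrarily small nonzero amounts. Their commutators fix an arc, so they would all lie in one cyclic group. But translation lengths in a cyclic group are discrete. Thus $D$ defines (3.1).

All these choices are Borel and invariant under homothety. This proves the claim. ∎

**Corollary 3.3.** *Let $N\lhd\Lambda$ be virtually free, and let $\Gamma$ and $C$ commute. Suppose that $\Gamma$ is virtually free, nonamenable, proper in $\Lambda$, and nowhere proper in $\Lambda/N$.*

1. *The group $\mathrm{Fix}_C(x)\le N$ is nonamenable almost everywhere.*
2. *If $C$ is virtually free, nonamenable and proper in $\Lambda$, then it is proper in $\Lambda/N$.*
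3. *If $N$ is a direct factor of $\Lambda$, then $C$ is bounded in $N$.*

**Proof.** The group $N$ is infinite, and by Lemma 3.1 the group $\Gamma$ has no partial measure on $\partial N$. Lemma 3.2 gives (1). Hence $C$ has a measure on the set of finite subsets of $N$ which generate a nonamenable group. The group $N$ acts on this set by conjugation with finite stabilizers. This gives (3), and Lemma 3.1 gives (2). ∎

### 3.2. Irreducible cocycles

Let $\mathcal F$ be a free factor system of an admissible group $A$, with at least three factors. Consider a cocycle $c:H\times X\to\mathrm{Stab}(\mathcal F)$. A subgroup of $H$ is *irreducible* if it has no partial measure on $\mathbb D$. The use of stationary measures below follows [Ho] and [GH2], and the use of boundary maps follows [GHL].

**Lemma 3.4.** *Let $\Gamma\le H$.*

1. *If $\Gamma$ is irreducible, every subgroup commuting with $\Gamma$ has a measure on $\partial\mathrm{FF}$.*
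2. *If $H$ is irreducible and $\Gamma\lhd H$ has a measure on $\mathbb D$, then $\Gamma$ has a measure on $\partial\mathrm{FF}$.*
3. *If $H$ is irreducible and $\Gamma\lhd H$ has a measure on $\partial\mathrm{FF}$, then $\Gamma$ has approximate measures on $\mathbb E$.*
4. *Suppose that $\Gamma$ is irreducible and that $c$ lifts to $\mathrm{Aut}^0(A)$. Where $\mathrm{Fix}_\Gamma(x)\le A$ is nonamenable, it is peripheral.*

**Proof.** (1) Let $\Pi$ be a Poisson boundary of $\Gamma$. By (P3), Theorem 2.2(1) and irreducibility, there is an equivariant map $\Pi\times X\to\mathrm{Prob}(K_\infty)$. For the same reasons, every equivariant map to $\mathrm{Prob}(\partial\mathrm{FF})$ is supported on at most two points. As in Lemma 3.2, the largest support is equivariant under the centralizer of $\Gamma$.

For the other parts, assume that $H$ is irreducible; in (4), take $H=\Gamma$. Fix $S_0\in\mathbb S$ with edges of length one, and put $S(h,x)=c(h,x)^{-1}S_0$. Let $\alpha_p$ be the Cesàro averages of the convolution powers of a symmetric probability measure of full support on $H$. For $\beta_p=\alpha_p$ or $\beta_p=\alpha_p*\alpha_p$, let $\nu$ be a weak-$*$ limit of the maps
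$$x\mapsto\sum_h\beta_p(h)\,\delta_{S(h,x)}\in\mathrm{Prob}(K).$$

The map $\nu$ is stationary. Its part outside $K_\infty$ gives a vector of $L^2(X,\ell^2(\mathbb D))$ fixed by the Markov operator, and hence fixed by $H$. This vector vanishes by irreducibility, so $\nu$ is carried by $K_\infty$. By Theorem 2.2(2), the closure in $K$ of a set of translates of $S_0$ which is bounded in $\mathrm{FF}$ misses $K_\infty$. So for every $R$,
$$\int_X\beta_p\{h:\ d(S_0,S(h,x))\le R\}\,dx\longrightarrow0.\tag{3.2}$$

(2) Let $D:X\to\mathrm{Fin}(\mathbb D)$ be $\Gamma$-equivariant. Let $r(x)<\infty$ bound the distance from $S_0$ to the splittings in which some member of $D(x)$ is elliptic. Then
$$d(S_0,c(\gamma,x)S_0)\le r(x)+r(\gamma x)\qquad(\gamma\in\Gamma).$$
Fix $\gamma\in\Gamma$. By normality, the distances
$$d\big(S(h,\gamma x),\,c(\gamma,x)S(h,x)\big)=d\big(S_0,\,c(h\gamma h^{-1},hx)S_0\big)$$
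are tight, uniformly in $h$. Average these pairs of trees and pass to a limit. We obtain a joining of $\nu(\gamma x)$ and $c(\gamma,x)\nu(x)$ carried by limits of pairs at bounded distance in $\mathrm{FF}$. Two arational trees forming such a limit have the same image under $\pi$. Hence $\pi_*\nu$ is $\Gamma$-equivariant.

(3) Theorem 2.2(4) gives $\Gamma$ approximate measures $m_l$ on $\mathbb S$. For fixed $p$, normality shows that
$$m_l^p(x)=\sum_h\alpha_p(h)\,c(h,x)^{-1}m_l(hx)$$
are also approximate measures as $l\to\infty$. By symmetry of $\alpha_p$, the average mass which $m_l^p$ gives to the $R$-ball about $S_0$ is
$$\int_X\int_{\mathbb S}\alpha_p\{h:\ d(s,S(h,x))\le R\}\,dm_l(x)(s)\,dx.$$
By the triangle inequality and Cauchy–Schwarz, its square is at most the integral in (3.2) with $\beta_p=\alpha_p*\alpha_p$ and radius $2R$. So it tends to zero as $p\to\infty$, uniformly in $l$.

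Choose $l$, $R$, $p$ and $l'$ large, in this order. Then $m_l\otimes m^p_{l'}$ is almost equivariant and almost carried by $\mathbb E$. Conditioning on $\mathbb E$ proves (3).

(4) Let $D:X\to\mathrm{Fin}(A)$ be equivariant. For $a\in D(x)$ we have $c(h,x)a\in D(hx)$. So the translation lengths of $a$ in the trees $S(h,x)$ are tight, uniformly in $h$. Thus $\nu(x)$-almost every $T$ is a projective limit of translates of $S_0$ in which $a$ has bounded length.

These translates have integer translation lengths, while $T$ has dense orbits. So the factors by which they are rescaled tend to zero, and $a$ is elliptic in $T$. Hence every finitely generated subgroup of $\mathrm{Fix}_\Gamma(x)$ is elliptic in $T$. Since arc stabilizers are trivial, the whole group is elliptic. Now apply Theorem 2.2(3). ∎

### 3.3. Cocycles defined on the stabilizer of a star

Let $G$ be admissible of rank $n\ge5$, and let $S$ be a star with centre $B$. Write $H=H_S$, and call the $n-3$ groups $\Gamma_{L,S}$ the *twist groups*.

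**Lemma 3.5.** *For a cocycle from $H$ to a virtually free group, every twist group is nowhere proper.*

**Proof.** Restricting to an $H$-invariant set, suppose that a twist group is proper. Identify it with $B=P_1*P_2*P_3$. Choose nontrivial $g_i\in P_i$ and put $t=g_1g_2$. Some $z\in H$ acts on $B$ by conjugating $P_1*P_2$ by $t$ and fixing $P_3$.

The element $z$ commutes with the nonamenable group $\langle t\rangle*P_3$, which is proper. By Corollary 3.3(3), with $N$ the whole target, $\langle z\rangle$ is bounded. Hence the cocycle is tight on the elements $z^mg_1z^{-m}=t^mg_1t^{-m}$. These are distinct elements of $B$, which contradicts properness. ∎

**Proposition 3.6.** *Let $G'$ be admissible of rank $n'$, and let $c:H\times X\to\mathrm{Out}^0(G')$ be a proper cocycle. Then $n\le n'$. If $n=n'$, then $H$ has a measure on the set of stars of $G'$.*

**Proof.** By (P1) it is enough to find a partial measure. We may therefore pass to invariant subsets and to the extensions of (P2).

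We first build a finite rooted tree of free factors with root $G'$. Each node $A$ carries a cocycle to $\mathrm{Out}^0(A)$. Nodes of rank at most $3$ are terminal. For any other node, consider the orbits of free factor systems of $A$ on which $H$ has a partial measure. The system of rank one factors is an example. Choose a system with the fewest factors, and use (P2) to make the cocycle preserve it. Its factors, with the restricted cocycles, are the children of $A$.

Call $A$ *split* if it has two children. Otherwise $H$ is irreducible relative to the chosen system, and we call $A$ *irreducible*. This property persists under later extensions.

A *stage* is a product of groups obtained from $\mathrm{Out}^0(G')$ by the following moves, each applied to one factor. We discard finite factors. Every stage carries a cocycle induced by $c$.

- **(a)** If $A$ is split, replace $\mathrm{Out}^0(A)$ by the stabilizer $\mathrm{Aut}^0(A_1)\times\mathrm{Aut}^0(A_2)$.
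- **(b)** If $A$ is irreducible, replace $\mathrm{Out}^0(A)$ by $\prod_i\mathrm{Out}^0(A_i)$, taken over its children.
- **(c)** Replace $\mathrm{Aut}^0(A)$ by $\mathrm{Out}^0(A)$.
- **(d)** If $A$ has rank $3$, delete $\mathrm{Out}^0(A)$.

There are finitely many stages. Shrinking $X$, we may assume that in each stage each twist group is proper everywhere or nowhere. Let $p$ be the number of twist groups which are proper in a given stage. Define the *weight* $w$ of a stage by adding $a-2$ for each factor $\mathrm{Out}^0(A)$ and $a-1$ for each factor $\mathrm{Aut}^0(A)$, where $a\geq2$ is the rank of $A$.

Move (a) changes neither $w$ nor $p$. Moves (c) and (d) lower $w$ by one, and they lower $p$ by at most one by Corollary 3.3(2).

Move (b) lowers $w$ by $m+m'-2$, where $m$ is the number of children and $m'$ is the number of children of rank at least $2$. This is at least $2$, because $m\ge3$ and $a\ge4$.

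Move (b) lowers $p$ by at most one. Indeed, by Lemmas 2.3, 3.1 and 3.4(3), a twist group which ceases to be proper has no partial measure on $\partial\mathrm{FF}$. By Lemma 3.4(2) it is irreducible. By Lemma 3.4(1) there cannot be two such groups.

Stages of weight at most one are virtually free, so they have $p=0$ by Lemma 3.5. By induction, every stage satisfies
$$p\le\max(w-1,0).\tag{3.3}$$
The initial stage has $p=n-3$ and $w=n'-2$. Hence $n\le n'$.

Assume from now on that $n=n'$. The initial stage satisfies $p=w-1$. By (3.3) and the estimates above, so does every stage of positive weight. Moreover, move (b) can occur only from weight $2$ to weight $0$.

**Claim 1.** *Let $\Gamma$ be a twist group which is proper in a stage $\mathrm{Aut}^0(A)\times\Lambda$. Suppose that the cocycle to $\mathrm{Out}^0(A)\times\Lambda$ takes values in a subgroup acting on a countable set with amenable stabilizers, and that $\Gamma$ has approximate measures on this set. Then $H$ has no partial measure on the set of subgroups of $A$ which are free factors of rank $2$.*

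Otherwise, by (P2), we may assume that the cocycle preserves such a subgroup $A_1$. The kernel of the restriction map to $\mathrm{Aut}^0(A_1)$ embeds in $\mathrm{Out}^0(A)\times\Lambda$, since $A_1$ has trivial centralizer in $A$. By Lemma 3.1, $\Gamma$ is proper in the virtually free group $\mathrm{Aut}^0(A_1)$. This contradicts Lemma 3.5 and proves the claim.

We apply Claim 1 as follows. A nonamenable subgroup of $A$ lies in at most one free factor of rank $2$. For a twist group $\Gamma'$, the map $x\mapsto\mathrm{Fix}_{\Gamma'}(x)$ is $H$-equivariant. So under the hypotheses of Claim 1, it cannot be both nonamenable and contained in such a factor.

**Claim 2.** *No node is irreducible.*

Otherwise take an irreducible node $A$ whose strict ancestors are split. The restriction on move (b) shows that $A$ has rank $4$ and that $\mathrm{Out}^0(A)$ is a stage. Since $n\ge5$, the node $A$ is not the root, so $\mathrm{Aut}^0(A)$ is also a stage. Two twist groups $\Gamma,\Gamma'$ are proper in $\mathrm{Aut}^0(A)$, and exactly one, say $\Gamma'$, is proper in $\mathrm{Out}^0(A)$.

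The group $\Gamma'$ ceases to be proper under move (b), so it is irreducible. By Corollary 3.3(1), the group $\mathrm{Fix}_{\Gamma'}(x)\le A$ is nonamenable. By Lemma 3.4(4) it is conjugate into a child of $A$, which must have rank $2$.

On the other hand, $\Gamma$ has approximate measures on $\mathbb E$ by Lemma 3.4(1) and (3). The stabilizers of points of $\mathbb E$ are amenable, since the kernel in Lemma 2.3 has finite index here. This contradicts Claim 1.

**Claim 3.** *Every split node has a child of rank one.*

Otherwise take a lowest node whose two children have rank at least $2$. There are two cases.

- **(i)** One child has rank at least $3$. Then a terminal node $A$ of rank $3$ lies at or below it. Using the other child, we reach a stage $\mathrm{Aut}^0(A)\times\Lambda_2$ with $\Lambda_2$ of weight one. Put $\Lambda_1=\mathrm{Out}^0(A)$.
- **(ii)** The node is $A=A_1*A_2$ with both children of rank $2$. It is not the root, and we reach the stage $\mathrm{Aut}^0(A)$. Put $\Lambda_i=\mathrm{Aut}^0(A_i)$.

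In both cases, passing from $\mathrm{Aut}^0(A)$ to $\mathrm{Out}^0(A)$ leads from weight $3$ to the stage $\Lambda_1\times\Lambda_2$ of weight $2$. Let $\Gamma$ be the twist group which ceases to be proper, and $\Gamma'$ the one which remains proper.

By Corollary 3.3(1), $\mathrm{Fix}_{\Gamma'}(x)\le A$ is nonamenable. By Lemma 3.5, $\Gamma'$ is nowhere proper in $\Lambda_1$ or in $\Lambda_2$. So $\Gamma$ is bounded in both, by Corollary 3.3(3). Thus Claim 1 applies.

The group $\Gamma'$ has a measure on the set of splittings $A=A_1*A_2$ with $A_1$ of rank $2$. In case (ii) this holds by construction. In case (i) it follows from Lemma 3.4(4), applied to the system of rank one factors.

Suppose that, with positive probability, $\mathrm{Fix}_{\Gamma'}(x)$ has an element which is hyperbolic in this splitting. Its axis takes finitely many orbits of turns at the vertex of $A_1$. So $\Gamma'$ has a partial measure on the set of pairs consisting of such a splitting and such an orbit of turns. An orbit of turns corresponds to an element of $A_1\setminus\{1\}$, whose stabilizer in $\mathrm{Aut}^0(A_1)$ is amenable. Hence $\Lambda_1$ acts on these pairs with amenable stabilizers. By Lemma 3.1, $\Gamma'$ is somewhere proper in $\Lambda_2$, which is false.

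Therefore $\mathrm{Fix}_{\Gamma'}(x)$ fixes a vertex, and so lies in a free factor of rank $2$. This contradicts Claim 1 and proves Claim 3.

By Claims 2 and 3, the nodes of rank at least $3$ form a chain
$$G'=A_n\supset A_{n-1}\supset\dots\supset A_3,\qquad A_{r+1}=A_r*P_r.$$
For $3\le r\le n-1$, exactly one twist group $\Gamma_r$ is proper in $\mathrm{Aut}^0(A_r)$ and nowhere proper in $\mathrm{Out}^0(A_r)$.

We show by induction on $r\ge4$ that, up to cohomology, the cocycle to $\mathrm{Out}^0(A_r)$ preserves a star $S_r$ with centre $A_3$ and leaves cutting off $P_3,\dots,P_{r-1}$. Here each $P_s$ may be replaced by a conjugate under $A_s$. For $r=4$ this is given.

Assume it for some $r<n$, and put $C=\Gamma_3\times\dots\times\Gamma_{r-1}$. Corollary 3.3(1), applied to $\Gamma_r$, shows that $\mathrm{Fix}_C(x)\le A_r$ is nonamenable.

Suppose that it contains an element hyperbolic in $S_r$, on a set of positive measure. As in Claim 3, there are $s\ge s'$ such that $C$, and hence $\Gamma_s$, has a partial measure on the orbits of turns at the centre between edges leading to conjugates of $P_s$ and $P_{s'}$. These orbits are already present in $S_{s+1}$. They are parametrized by elements $a\in A_3$, with $a\ne1$ if $s=s'$.

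The kernel of $\mathrm{Stab}(S_{s+1})\to\mathrm{Out}^0(A_s)$ is virtually the group of twists of $P_s$ by $A_3$. These twists act on $a$ by translation if $s>s'$, and by conjugation if $s=s'$. In both cases the stabilizers are amenable. By Lemma 3.1, $\Gamma_s$ is somewhere proper in $\mathrm{Out}^0(A_s)$, a contradiction.

So $\mathrm{Fix}_C(x)$ fixes a unique vertex of $S_r$, which lies in the orbit of the centre. This vertex depends $H$-equivariantly on $x$. Attaching the edge of $A_r*P_r$ there produces $S_{r+1}$. The star $S_n$ gives the required measure. ∎

**Remark 3.7.** If $c$ takes values in the stabilizer of a leaf, we can use that leaf to split the root. The resulting measure is then carried by stars containing this leaf.

## 4. Measure equivalence rigidity

### 4.1. Proof of Theorem 1.3 for outer automorphism groups

Let $\Sigma$ be a coupling of $\Lambda=\mathrm{Out}^0(G)$ and $\Lambda'=\mathrm{Out}^0(G')$. A fundamental domain for $\Lambda'$ gives a cocycle $\Lambda\times X\to\Lambda'$ on $X=\Lambda'\backslash\Sigma$. It is proper by (P5). For $\Gamma\le\Lambda$, a measure on $Z$ is the same as a $\Gamma$-invariant, $\Lambda'$-equivariant map $\Sigma\to\mathrm{Prob}(Z)$.

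Apply Proposition 3.6 in both directions. The two ranks are equal. For each star $S$ of $G$ we obtain an $H_S$-invariant, $\Lambda'$-equivariant map $f_S$ from $\Sigma$ to probability measures on the stars of $G'$. Symmetrically we obtain maps $g_{S'}$.

**Lemma 4.1.** *For almost every $\omega$, the measures $f_S(\omega)$ and $g_{S'}(\omega)$ are Dirac masses, and they define mutually inverse bijections between the sets of stars. If $\Sigma_{S,S'}=\{\omega:f_S(\omega)=\delta_{S'}\}$ is not null, it is a coupling of $H_S$ and $H_{S'}$.*

**Proof.** The measure $f_S(\omega)(\{S'\})\,d\omega$ is invariant under $H_S\times H_{S'}$, and a fundamental domain for $H_{S'}$ has finite mass for it. Integrating $g_{S'}$ over this domain gives a finite $H_S$-invariant measure on the stars of $G$. By Lemma 2.1(3) it is carried by $S$. So $g_{S'}(\omega)=\delta_S$ whenever $f_S(\omega)(\{S'\})>0$. The symmetric statement finishes the proof. ∎

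**Lemma 4.2.** *There is a finite invariant partition of $\Sigma_{S,S'}$ with the following property. On each part there is a bijection $L\mapsto L'$ from $S$ to $S'$ such that $\Gamma_{L,S}$ is bounded in $\mathrm{Out}^0(A_{L'})$.*

**Proof.** Consider the cocycle from $H_S$ to $H_{S'}$, and let $B'$ be the centre of $S'$. Forget the coordinates of $H_{S'}$ one at a time. This gives $n-3$ quotient maps, each with kernel $B'$ up to finite groups, ending at the virtually free group $\mathrm{Out}^0(B')$. Partition the space so that each twist group is proper everywhere or nowhere in each quotient.

By Corollary 3.3(2) and Lemma 3.5, exactly one twist group ceases to be proper at each step. Let $L'$ be the coordinate forgotten when this happens to $\Gamma_{L,S}$. Let $C$ be the product of the other twist groups. By Corollary 3.3(1), the group $E(x)=\mathrm{Fix}_C(x)\le B'$, taken in the coordinate $\rho_{L'}$, is nonamenable.

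Let $U(x)\le\mathrm{Aut}^0(B')$ be the pointwise stabilizer of $E(x)$. Since $B'$ is finitely generated and linear, Hilbert's basis theorem shows that $U(x)$ is the pointwise stabilizer of a finite subset of $E(x)$. So $U$ takes countably many values. It defines an $H_S$-invariant, $H_{S'}$-equivariant map on the coupling. As $H_S$ has a fundamental domain of finite measure, $U(x)$ has a finite conjugacy class almost everywhere.

Hence $U(x)$ is normalized by the inner automorphisms from some finite index normal subgroup $B_0\le B'$. Let $u\in U(x)$ and $b\in B_0$. Then $u$ fixes both $E(x)$ and $bE(x)b^{-1}$ pointwise. So $b^{-1}u(b)$ centralizes $E(x)$, and $u(b)=b$. Repeating this with $B_0$ in place of $E(x)$ and with any $b\in B'$ gives $u=1$.

Thus $E(x)$ contains a finite set with finite stabilizer, and $C$ is bounded in the coordinate $\rho_{L'}$. Letting $L$ vary, we find that $\Gamma_{L,S}$ is bounded in every coordinate except $\rho_{L'}$. These other coordinates determine the restriction to $A_{L'}$ up to a finite group. ∎

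Let $\mathcal P$ be the set of pairs consisting of a leaf $L'$ of $G'$ and the conjugacy class of a finite tuple generating $A_{L'}$. A *label* of an infinite subgroup $\Gamma\le\Lambda$ is a map from $\Sigma$ to the leaves of $G'$ such that $\Gamma$ has a measure on $\mathcal P$ lying over this map.

Labels are unique. Indeed, where two labels differ, $\Gamma$ is bounded by Lemma 2.1(2), contrary to properness. A label of $\Gamma$ is also a label of each of its infinite subgroups.

By Lemma 4.2, every $\Gamma_{L,S}$ has a label.

**Claim.** *This label does not depend on $S$.*

A basis containing $L$ determines a star containing $L$ for each choice of three other indices as centre. If two choices share indices $a,b$, both twist groups contain the infinite group of twists of $L$ by $P_a*P_b$. So their labels agree, and the label depends only on $L$ and the basis. Two $i$-adjacent bases containing $L$ share a star containing $L$ whose centre includes the index $i$. The claim now follows from the connectedness statement in Section 2.1.

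Write $\varphi_\omega(L)$ for this label. Uniqueness gives
$$\varphi_{(\lambda,\lambda')\omega}=\lambda'\circ\varphi_\omega\circ\lambda^{-1}.\tag{4.1}$$
By Lemma 4.2, $\varphi_\omega$ maps each star bijectively onto the corresponding star of Lemma 4.1. Let $\psi_\omega$ be the map obtained by exchanging $G$ and $G'$. Then $\psi_\omega\varphi_\omega$ preserves every star. Each leaf is the intersection of the stars containing it, so $\psi_\omega\varphi_\omega$ is the identity. Likewise $\varphi_\omega\psi_\omega$ is the identity.

Let $L,L_1$ be distinct compatible leaves. Take a basis containing both, and two indices $a,b$ different from their types. The infinite group $\Gamma$ of twists of $L$ by $P_a*P_b$ preserves $L_1$. By (4.1), it has a measure on the set of pairs consisting of a leaf and a point of $\mathcal P$, lying over $(\varphi_\omega(L_1),\varphi_\omega(L))$.

By properness, the stabilizers of these pairs are almost surely infinite. So a twist of $\varphi_\omega(L)$ of infinite order preserves $\varphi_\omega(L_1)$. By Lemma 2.1(1), these two leaves are compatible. The same argument applies to $\psi_\omega$.

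Thus $\varphi_\omega$ is an isomorphism between the graphs of leaves. By Proposition A.1 it is induced by a unique isomorphism $G\to G'$ modulo conjugation. Together with (4.1), this gives the required map. ∎

### 4.2. Proof of Theorem 1.3 for automorphism groups

Let $G$ have rank at least $4$, and let $L_0$ be the leaf defined by $G*\mathbb Z/2\mathbb Z$. This group has rank at least $5$. By (2.1), the stabilizer of $L_0$ in $\mathrm{Out}^0(G*\mathbb Z/2\mathbb Z)$ is $\mathrm{Aut}^0(G)$. Define $L_0'$ in the same way.

Repeat Section 4.1 using only stars and bases which contain the distinguished leaf, and only leaves compatible with it. The stabilizers of these stars lie in $\mathrm{Aut}^0(G)$ and $\mathrm{Aut}^0(G')$. Remark 3.7 supplies the maps $f_S$ and $g_{S'}$. Lemmas 4.1 and 4.2 and the claim are unchanged. Two further points need comment.

First, $L_0$ is the intersection of all the stars under consideration, so $\varphi_\omega(L_0)=L_0'$. The stars containing another leaf $L$ intersect in $\{L_0,L\}$. So $\varphi_\omega$ and $\psi_\omega$ are again inverse to each other.

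Second, in the proof of compatibility the indices $a,b$ must also avoid the type of $L_0$. This is possible because there are at least five indices.

The second part of Proposition A.1 now gives the result. ∎

### 4.3. Proof of Theorems 1.1 and 1.2

We use the following form [Ki, Theorem 6.1] of an argument of Furman [Fu1] and Monod–Shalom [MS]. Let $\Lambda$ have finite index in $\widehat\Lambda$, and suppose that:

- every nontrivial element of $\widehat\Lambda$ has infinitely many conjugates under $\Lambda$;
- every self-coupling of $\Lambda$ has an equivariant map to $\widehat\Lambda$.

Then for every coupling of $\Lambda$ with a countable group $\Delta$, there is a homomorphism $\Delta\to\widehat\Lambda$ with finite kernel and finite index image, and an equivariant map from the coupling to $\widehat\Lambda$.

The second hypothesis is Theorem 1.3. For the first, suppose that $\theta\in\widehat\Lambda$ centralizes a finite index subgroup of $\Lambda$. For every star $S$ used in Section 4.1 or 4.2, the star $\theta S$ has finite $H_S$-orbit. So $\theta S=S$ by Lemma 2.1(3). Hence $\theta$ fixes all the leaves under consideration, and $\theta=1$ by Proposition A.1.

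This proves Theorem 1.2(1), and with it Theorem 1.1. Finally, a stable orbit equivalence between free ergodic actions defines an ergodic coupling. When this coupling has a countable coupling as a quotient, the actions are virtually conjugate [Fu2, Lemma 4.18]. This proves Theorem 1.2(2). ∎

## Appendix A. The graph of leaves

The *graph of leaves* of $G$ has an edge between any two distinct compatible leaves. For $G=G'=W_n$, the first part of the following proposition is due to Guerch [G2]. The recovery of a group law from a family of partitions, in the second step, is classical; see [BCPS].

**Proposition A.1.** *Let $G,G'$ be admissible of the same rank.*

1. *If the rank is at least $5$, every isomorphism between their graphs of leaves is induced by a unique isomorphism $G\to G'$ modulo conjugation.*
2. *If the rank is at least $4$, every isomorphism between the links of $L_0$ and $L_0'$ is induced by a unique isomorphism $G\to G'$.*

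**Proof.** Let $n\ge5$ be the rank of the ambient group, which is $G$ in (1) and $G*\mathbb Z/2\mathbb Z$ in (2). In case (2), give $L_0$ the type $0$ and consider only bases containing it. The letters $i,j$ will then denote nonzero types, while $l,m$ may be $0$.

The graph isomorphism $\varphi$ preserves bases and adjacency. The bijection it induces on types is the same at adjacent bases. After renumbering, we may assume that it preserves types.

Fix a basis $\mathbf b=(P_l)$. Its *$i$-panel* is the set of bases $i$-adjacent to it, including $\mathbf b$. They are obtained by conjugating each $P_l$, $l\ne i$, by an element $\alpha_l\in P_i$. So the panel is $P_i^{n-1}$ modulo diagonal left multiplication. For $j\neq i$ put
$$\mathrm{supp}_j(\alpha)=\{l\ne i,j:\ \alpha_l\ne\alpha_j\}.$$
Call $\alpha$ *$l$-elementary* if all its coordinates except $\alpha_l$ agree, and $\alpha_l$ is different.

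*Step 1: $\varphi$ preserves $l$-elementary adjacencies.* The bases sharing with $\mathbf b$ all leaves of types other than $i,j$ are parametrized by $(P_i*P_j)^{n-2}$. The two kinds of adjacency are left multiplication by $P_i^{n-2}$ and by $P_j^{n-2}$.

Take $\alpha$ in the $i$-panel and $\beta$ in the $j$-panel, normalized by $\alpha_j=\beta_i=1$. Say that they *span a square* if some basis is $j$-adjacent to $\alpha$ and $i$-adjacent to $\beta$. This means that $P_j\alpha_l\cap P_i\beta_l\ne\emptyset$ for all $l$. Equivalently, $\mathrm{supp}_j(\alpha)$ and $\mathrm{supp}_i(\beta)$ are disjoint. The fourth corner is then unique.

Every subset of the remaining $n-2$ indices is a support. So two elements $\beta$ have the same support exactly when they span squares with the same elements $\alpha$. The number of these classes spanning a square with a given $\alpha$ is $2^{n-2-|\mathrm{supp}_j(\alpha)|}$. Hence $\varphi$ preserves each $|\mathrm{supp}_j(\alpha)|$. Finally, $\alpha$ is $l$-elementary if and only if this number is $1$ whenever $j\ne l$, and $n-2$ whenever $j=l$.

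*Step 2: on each panel, $\varphi$ is given by a group isomorphism.* Normalize one coordinate to be $1$, so that the $i$-panel becomes $P_i^{n-2}$. By Step 1, $\varphi$ acts on it as a product of bijections $\varphi_l:P_i\to P_i'$ fixing $1$. It also preserves the orbits of diagonal left multiplication, since these are the elementary adjacencies in the normalized coordinate. Therefore
$$\varphi_l(gh)=\varphi_m(g)\varphi_l(h)\qquad(l\ne m).$$
So all the $\varphi_l$ equal a single isomorphism $\theta_i:P_i\to P_i'$.

The $\theta_i$ define an isomorphism $\theta:G\to G'$ which agrees with $\varphi$ on all panels of $\mathbf b$. It is the only one that does so, modulo conjugation in case (1). This proves uniqueness. Composing with $\theta^{-1}$, we may assume that $G=G'$ and that $\varphi$ fixes all panels of $\mathbf b$ pointwise.

*Step 3: this property passes to adjacent bases.* Let $j\ne i$. Every basis in the $i$-panel of $\mathbf b$ is reached by a sequence of $l$-elementary adjacencies with $l\ne j$. So it suffices to treat one such adjacency $\alpha$, assuming that $\varphi$ fixes the $i$-panel and the $j$-panel of $\mathbf b$ pointwise.

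Choose $m\notin\{i,j,l\}$. Every $m$-elementary $\beta$ in the $j$-panel spans a square with $\alpha$, so $\varphi$ fixes the fourth corner. These corners are all the $m$-elementary elements of the $j$-panel of $\alpha$. By Step 2, $\varphi$ fixes that whole panel.

By connectedness, $\varphi$ fixes every basis, and hence every leaf. ∎
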